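# Further progress on the generalized Nash-Williams problem: decompositions into $K_4$ and larger cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fractional $K_r$-decomposition of a graph gives nonnegative weights to its copies of $K_r$ so that every edge receives total weight one. We prove that minimum degree $0.87n$ guarantees a fractional $K_4$-decomposition of an $n$-vertex graph. The previous bound, due to Zhang and Ge, was $\frac{31}{33}n\approx0.939n$. For every $r\ge4$ we show that minimum degree $(1-\frac1{3r-4})n$ guarantees a fractional $K_r$-decomposition, and for large $r$ we replace $3r-4$ by $(1+\frac{\sqrt3}2+o(1))r\approx1.87r$. Both results improve Montgomery's $100r$. Exact decompositions of large divisible graphs follow.

## 1. Introduction

An *$F$-decomposition* of a graph $G$ is a partition of $E(G)$ into copies of $F$. It can exist only if $G$ is *$F$-divisible*, that is, $e(F)$ divides $e(G)$ and the greatest common divisor of the degrees of $F$ divides every degree of $G$. Nash-Williams [11] conjectured that for $F=K_3$ and large $n$ this suffices whenever $G$ has $n$ vertices and $\delta(G)\ge\frac34n$. Gustavsson [8] proposed the bound $(1-\frac1{r+1})n$ for $F=K_r$.

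In a *fractional $K_r$-decomposition*, the copies of $K_r$ receive nonnegative weights which sum to one on each edge. Let $\delta^*_{K_r}$ be the infimum of those $\delta$ for which every large $n$-vertex graph of minimum degree at least $\delta n$ has one. Building on Barber, Kühn, Lo and Osthus [2], Glock, Kühn, Lo, Montgomery and Osthus reduced the exact problem to the fractional one.

**Theorem 1.1** ([7]). *Let $\varepsilon>0$ and let $F$ have chromatic number $r\ge3$. Every sufficiently large $F$-divisible graph $G$ on $n$ vertices with $\delta(G)\ge(\max\{\delta^*_{K_r},1-\frac1{r+1}\}+\varepsilon)n$ has an $F$-decomposition.*

Delcourt and Postle recently proved Nash-Williams' conjecture. We use the fractional part of their work.

**Theorem 1.2** ([5]). *Every graph $G$ on $n$ vertices with $\delta(G)\ge\frac34n$ has a fractional $K_3$-decomposition.*

Much less is known for $r\ge4$. Following earlier bounds, including those in [1, 12], Montgomery [9] proved $\delta^*_{K_r}\le1-\frac1{100r}$. Zhang and Ge [13] adapted the method of [4] to obtain $\delta^*_{K_4}\le\frac{31}{33}$. In the other direction, Delcourt, Henderson, Lesgourgues and Postle [3] disproved Gustavsson's conjecture for all $r\ge4$. Their examples give $\delta^*_{K_4}>0.803$, and $\delta^*_{K_r}\ge1-1/\big((\frac{1+\sqrt2}2-o(1))r\big)$ as $r\to\infty$.

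Our main result is the following.

**Theorem 1.3.** *Every graph $G$ on $n$ vertices with $\delta(G)\ge0.87n$ has a fractional $K_4$-decomposition.*

The proof passes from $K_{r-1}$ to $K_r$, and so it can be iterated.

**Theorem 1.4.** *Let $r\ge4$. Every graph $G$ on $n$ vertices with $\delta(G)\ge(1-\frac1{3r-4})n$ has a fractional $K_r$-decomposition.*

For large cliques, a randomized version of the argument does better and does not use Theorem 1.2.

**Theorem 1.5.** *For every $\gamma>0$ and all sufficiently large $r$, every graph $G$ on $n$ vertices with*
$$\delta(G)\ge\Big(1-\frac1{(1+\sqrt3/2+\gamma)r}\Big)n$$
*has a fractional $K_r$-decomposition.*

Theorem 1.1 turns each of these into a statement about exact decompositions. For example, we obtain the following.

**Corollary 1.6.** *Let $\varepsilon>0$ and let $F$ have chromatic number $r\ge4$. Every sufficiently large $F$-divisible graph $G$ on $n$ vertices with $\delta(G)\ge(1-\frac1{3r-4}+\varepsilon)n$ has an $F$-decomposition. If $r=4$, and in particular if $F=K_4$, then $\delta(G)\ge(0.87+\varepsilon)n$ suffices.*

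To prove Theorem 1.3, we decompose the neighbourhood of each vertex $v$ into triangles and add $v$ to them. This covers an edge in proportion to its codegree. We remove the resulting imbalance by lowering vertex and edge weights inside the neighbourhoods, and find suitable weights as a fixed point. Unlike [13], we use no edge-gadgets.

Several ingredients have precedents. Cliques are weighted one vertex at a time in [4, 13]. Covering the edges almost uniformly by a random clique and then correcting the error is Montgomery's strategy [9]. Our lowering of weights is akin to the equalizing coin flips of the nibble method. Farkas' lemma is applied to decompositions in [5, 6].

## 2. Fractional $K_r$-decompositions

For a finite set $V$, let $\mathcal C_r$ be the cone generated by the indicator functions of the edge sets of the complete graphs on $r$-subsets of $V$. This cone is closed. A graph on $V$ has a fractional $K_r$-decomposition exactly when the indicator function of its edge set lies in $\mathcal C_r$.

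A *weighted graph* is a triple $(V,\lambda,g)$, where $\lambda:V\to[0,\infty)$ and $g:V\times V\to[0,1]$ is symmetric with $g(x,x)=0$. The *defect* of $x$ is
$$\operatorname{def}(x)=\sum_{y\in V}\lambda(y)(1-g(x,y)).$$
The weighted graph is *$d$-dense* if every defect is at most $d\lambda(V)$. It is *$K_r$-decomposable* if $xy\mapsto\lambda(x)\lambda(y)g(x,y)$ lies in $\mathcal C_r$. Let $P(r,d)$ denote the statement that every $d$-dense weighted graph is $K_r$-decomposable.

Taking $\lambda=1/n$ and $g$ the adjacency function, we see that $P(r,d)$ gives a fractional $K_r$-decomposition whenever $\delta(G)\ge(1-d)n$. The base case of our induction follows from a blow-up argument, as in [3].

**Lemma 2.1.** *$P(3,\frac14)$ holds.*

**Proof.** First let $\lambda$ and $g$ be rational, and let $q$ be a common denominator of the values of $g$. For a suitable integer $L$, replace each $x$ by an independent set of size $L\lambda(x)$, split into $q$ equal parts indexed by $\mathbb Z_q$. For each pair $xy$, join part $i$ of $x$ completely to the parts $i+1,\dots,i+qg(x,y)$ of $y$.

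A copy of $x$ has exactly $L\operatorname{def}(x)$ non-neighbours, itself included, so Theorem 1.2 applies. Every triangle meets three different classes. Projecting to $V$ therefore shows that $L^2\lambda(x)\lambda(y)g(x,y)$ lies in $\mathcal C_3$.

In general, add a vertex of small positive weight, with $g=1$ to all other vertices. All the defect inequalities become strict, so they persist under rational approximation. Now let the new weight and the approximation error tend to zero, and use that $\mathcal C_3$ is closed. $\square$

The next lemma allows us to assume that the defects are close to $d$ on average.

**Lemma 2.2.** *To prove $P(r,d)$, it suffices to consider $d$-dense weighted graphs with $\lambda>0$, $\lambda(V)=1$ and*
$$\sum_x\lambda(x)(d-\operatorname{def}(x))\le\frac{(r-1)d^2}4.\tag{2.1}$$

**Proof.** Delete the vertices of weight zero and normalize $\lambda$. Consider all $g'\le g$ such that $(V,\lambda,g')$ is a $d$-dense weighted graph and $\lambda(x)\lambda(y)(g-g')(x,y)$ lies in $\mathcal C_r$. These form a nonempty compact set. Choose $g'$ in it with $\sum\lambda(x)\lambda(y)g'(x,y)$ minimal. It is enough to decompose $(V,\lambda,g')$.

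Let $Z$ be the set of vertices whose defect for $g'$ is less than $d$, and put $z=\lambda(Z)$. The support of $g'$ has no $K_r$ inside $Z$, since otherwise we could subtract a small multiple of it. The weighted Turán theorem [10] now gives
$$\sum_{x,y\in Z}\lambda(x)\lambda(y)g'(x,y)\le\Big(1-\frac1{r-1}\Big)z^2.$$
Hence, for $g'$, the left side of (2.1) is at most $dz-z^2/(r-1)\le(r-1)d^2/4$. $\square$

From here to the end of Section 4, let $r\ge4$ and put
$$c=\frac1{r-2},\qquad b=1+2c.$$

**Lemma 2.3.** *Let $(V,\nu,g)$ be a weighted graph and let $f:V\times V\to[0,1]$ be symmetric. Suppose that for every $v\in V$ the link $L_v=(V,\ \nu(\cdot)g(v,\cdot),\ gf)$ is $K_{r-1}$-decomposable. Then $\nu(x)\nu(y)g(x,y)W(x,y)$ lies in $\mathcal C_r$, where*
$$W(x,y)=\sum_z\nu(z)g(x,z)g(y,z)\big(f(x,y)+cf(x,z)+cf(y,z)\big).$$

**Proof.** Decompose each $L_v$. No clique of positive weight in this decomposition contains $v$. Add $v$ to each clique and multiply its weight by $\nu(v)$.

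Fix a pair $xy$. The links $L_z$ with $z\ne x,y$ contribute the terms containing $f(x,y)$. A clique of $L_x$ through $y$ has $r-2$ edges at $y$, so these cliques have total weight
$$c\sum_z\nu(y)g(x,y)\,\nu(z)g(x,z)\,g(y,z)f(y,z).$$
After multiplication by $\nu(x)$, this gives the terms containing $f(y,z)$. The link $L_y$ gives the remaining terms. $\square$

The following induction step is proved in Sections 3 and 4.

**Theorem 2.4.** *Let $0<s,t\le d\le0.13$ and put $E=bd+cs$. Suppose that $P(r-1,d')$ holds and that*
$$d+s\le d'(1-t-d),\tag{C1}$$
$$\frac{b(r-1)d^2}4+cs<t\big(b(1-t-3d)-2cs\big),\tag{C2}$$
$$bd^2+\frac{c^2s^2}b+\frac{E^2}{2b(1-t)}\Big(\frac{(r-1)d}4+t\Big)\le s\big(1-t-(b+1)d\big).\tag{C3}$$
*Then $P(r,d)$ holds.*

**Proof of Theorems 1.3 and 1.4.** Start from Lemma 2.1 and apply Theorem 2.4 twice, with the parameters below. In the last three columns, left sides are rounded up and right sides are rounded down.

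| $r$ | $d'$ | $d$ | $s$ | $t$ | (C1) | (C2) | (C3) |
|---|---|---|---|---|---|---|---|
| 4 | $1/4$ | $0.13$ | $0.072$ | $0.06$ | $0.2020<0.2025$ | $0.0614<0.0616$ | $0.0382<0.0396$ |
| 5 | $0.13$ | $1/11$ | $0.023$ | $0.025$ | $0.1140<0.1149$ | $0.0215<0.0288$ | $0.0148<0.0168$ |

This proves Theorem 1.3, and Theorem 1.4 for $r\le5$. For $r\ge6$, use induction with
$$d=\frac1{3r-4},\qquad d'=\frac1{3r-7}=\frac d{1-3d},\qquad t=\frac d3,\qquad s=\frac{5d^2}{3(1-3d)}.$$
Then (C1) holds with equality. We also have
$$d\le\tfrac1{14},\quad 1\le b\le\tfrac32,\quad c\le3.5d,\quad s\le2.13d^2,\quad cs\le0.04d,\quad (r-1)d\le\tfrac5{14}.$$

After division by $b$, the left side of (C2) is less than $0.13d$. The right side is at least $\frac d3(1-\frac{10}3d-0.08d)>0.25d$.

Since $t+(b+1)d<3d$, the right side of (C3) is at least $\frac53d^2$. The left side is at most
$$\Big(1.5+0.0016+\frac{1.54^2}3\cdot\frac{42}{41}\Big(\frac5{56}+\frac1{42}\Big)\Big)d^2<1.6d^2.$$
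Thus Theorem 2.4 applies. $\square$

## 3. Formulating a nonlinear system

Assume the hypotheses of Theorem 2.4, and let $(V,\lambda,g)$ be as in Lemma 2.2. Our unknowns are a function $\mu:V\to[\frac34,1]$ and a symmetric function $h:V\times V\to[0,1]$. We shall apply Lemma 2.3 with $\nu=\mu\lambda$ and $f=1-h$.

Put
$$m=\nu(V),\qquad D=1-g,\qquad k=1-gf=D+gh,$$
$$\Delta(x)=\sum_y\nu(y)D(x,y),\qquad K(x)=\sum_y\nu(y)k(x,y),\qquad\eta(x)=d-\Delta(x).$$
For functions $P,Q$ on $V\times V$, write $(P\circ Q)(x,y)=\sum_z\nu(z)P(x,z)Q(z,y)$. The weighted codegree is
$$N(x,y)=(g\circ g)(x,y)=m-\Delta(x)-\Delta(y)+(D\circ D)(x,y).$$
Finally, define
$$A=\frac{bm}2-E,\qquad e(x)=(1+c)\eta(x)+c\max\{d+s-K(x),0\},\qquad\sigma(x)=\sqrt{A+e(x)}-\sqrt A,$$
$$\Phi(x,y)=(\sigma(x)-\sigma(y))^2+\big(D\circ D+c\,D\circ k+c\,k\circ D\big)(x,y).$$

Since $0\le\Delta\le d$ and $K\ge\Delta$, we have
$$0\le e(x)\le b\eta(x)+cs\le E.\tag{3.1}$$
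Moreover, $2c/b\le\frac12$ gives $2E/b\le\frac52d$. As $m\ge\frac34$, it follows that $A>0$ and
$$\frac A{A+e(x)}\ge\frac A{A+E}=1-\frac{2E}{bm}\ge1-\frac{10d}3>\frac9{16}.\tag{3.2}$$
Consequently
$$\sigma(x)^2=e(x)\,\frac{\sqrt{A+e(x)}-\sqrt A}{\sqrt{A+e(x)}+\sqrt A}\le\frac{e(x)}7.\tag{3.3}$$

The system to be solved is
$$\mu(x)=\sqrt{\frac A{A+e(x)}},\qquad h(x,y)=\frac{\Phi(x,y)}{N(x,y)}\qquad(x,y\in V).\tag{S}$$

**Lemma 3.1.** *If (S) has a solution with $m\ge1-t$ and $K(x)\le d+s$ for all $x$, then $(V,\lambda,g)$ is $K_r$-decomposable.*

**Proof.** The link $L_v$ has total vertex weight $m-\Delta(v)\ge1-t-d$, and the defect of $x$ in it is at most $K(x)\le d+s$. By (C1) it is $d'$-dense, so Lemma 2.3 applies.

Since $K\le d+s$, the function $a=A+e$ satisfies
$$a(x)=\tfrac b2m-(1+c)\Delta(x)-cK(x).$$
Also,
$$\sum_z\nu(z)g(x,z)g(y,z)f(y,z)=m-\Delta(x)-K(y)+(D\circ k)(x,y).$$
Using this identity and the one with $x$ and $y$ exchanged, we obtain
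$$\begin{aligned}W(x,y)&=a(x)+a(y)+\big(D\circ D+c\,D\circ k+c\,k\circ D\big)(x,y)-h(x,y)N(x,y)\\&=a(x)+a(y)-\big(\sqrt{a(x)}-\sqrt{a(y)}\big)^2\\&=\frac{2A}{\mu(x)\mu(y)}.\end{aligned}$$
Hence $2A\lambda(x)\lambda(y)g(x,y)$ lies in $\mathcal C_r$. $\square$

## 4. Solving the system

We first show that a solution exists, and then that every solution satisfies the hypotheses of Lemma 3.1.

**Lemma 4.1.** *The system (S) has a solution.*

**Proof.** The admissible pairs $(\mu,h)$ form a compact convex set. On this set $N\ge m-2d>0$, so the right sides of (S) are continuous. By (3.2), the first takes values in $[\frac34,1]$.

The second is symmetric and nonnegative. Since $D\circ k\le d$ and $k\circ D\le d$, inequality (3.3) gives
$$\Phi\le\frac E7+D\circ D+2cd\le D\circ D+1.36d\le D\circ D+\frac34-2d\le N.$$
So the second is at most $1$, and Brouwer's fixed point theorem applies. $\square$

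Fix a solution for the rest of this section.

**Lemma 4.2.** *We have $m\ge1-t$ and $\sum_x\lambda(x)\eta(x)\le d\big(\frac{(r-1)d}4+t\big)$.*

**Proof.** Put $\theta=1-m=\sum_x\lambda(x)(1-\mu(x))$, so $0\le\theta\le\frac14$. We have
$$\eta(x)=d-\operatorname{def}(x)+\sum_y\lambda(y)(1-\mu(y))D(x,y).$$
By (2.1) and the symmetry of $D$,
$$\sum_x\lambda(x)\eta(x)\le\frac{(r-1)d^2}4+d\theta.\tag{4.1}$$

By (S), $e=A(\mu^{-2}-1)\ge2A(1-\mu)$. Average this over $\lambda$, use (3.1) and (4.1), and substitute $2A=b(1-\theta-2d)-2cs$. The result is
$$\theta\big(b(1-\theta-3d)-2cs\big)\le\frac{b(r-1)d^2}4+cs.$$
The left side is increasing on $[0,\frac14]$, because its derivative is at least $b(\frac12-\frac72d)>0$. So (C2) forces $\theta<t$. The second assertion now follows from (4.1). $\square$

**Lemma 4.3.** *The quantity $X=\sum_y\nu(y)\sigma(y)^2$ satisfies $bd^2+X\le s(m-(b+1)d)$.*

**Proof.** Let $\psi(u)=u^2/(4(A+u))$, which is increasing and convex for $u\ge0$. We have $\sigma=e/(\sqrt{A+e}+\sqrt A)$ and
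$$\big(\sqrt{A+e}+\sqrt A\big)^2\ge4\sqrt{A(A+e)}=4\mu(A+e).$$
Thus $\mu\sigma^2\le\psi(e)$. Since $0\le\eta\le d$, convexity and (3.1) give
$$\mu\sigma^2\le\psi(cs+b\eta)\le\psi(cs)+\frac\eta d\,\psi(E).$$

By Lemma 4.2, $4A\ge2b(1-\frac72d)\ge b$, so $\psi(cs)\le c^2s^2/b$. Also
$$\psi(E)=\frac{E^2}{2bm}\le\frac{E^2}{2b(1-t)}.$$
Averaging over $\lambda$ and using Lemma 4.2 shows that $bd^2+X$ is at most the left side of (C3). The right side of (C3) is at most $s(m-(b+1)d)$. $\square$

**Lemma 4.4.** *Every $x\in V$ satisfies $K(x)\le d+s$.*

**Proof.** Choose $x$ with $\kappa=K(x)$ maximal, and suppose that $\kappa>d+s$. Then $e(x)=(1+c)\eta(x)$, and (3.3) gives
$$m\sigma(x)^2\le\tfrac3{14}\eta(x)\le(m-2d)\eta(x).\tag{4.2}$$

Note that $\sum_y\nu(y)g(x,y)h(x,y)=\kappa-d+\eta(x)$, and that $(m-2d)h\le\Phi$ by (S). Therefore
$$(m-2d)(\kappa-d+\eta(x))\le\sum_y\nu(y)\Phi(x,y)\le m\sigma(x)^2+X+d^2+2cd\kappa.$$
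In the last step we used $(\sigma(x)-\sigma(y))^2\le\sigma(x)^2+\sigma(y)^2$, together with the fact that the $\nu$-weighted row sums of $D$ and $k$ are at most $d$ and $\kappa$.

Applying (4.2) and rearranging yields
$$(\kappa-d)(m-(b+1)d)\le bd^2+X.$$
Since $\kappa-d>s$ and $m>(b+1)d$, this contradicts Lemma 4.3. $\square$

**Proof of Theorem 2.4.** By Lemmas 4.1, 4.2 and 4.4, the hypothesis of Lemma 3.1 holds for every weighted graph as in Lemma 2.2. $\square$

## 5. Large cliques

We now construct a random clique whose size is not fixed in advance. The notation of Sections 3 and 4 is no longer in force. Let
$$\alpha=\frac{1+\sqrt3}2,\qquad\varphi=\sqrt3-1.$$
These constants satisfy
$$\alpha^2=1+\tfrac{\sqrt3}2,\qquad\tfrac\varphi2=\alpha-1,\qquad\alpha\varphi=1,\qquad\alpha+(1-\varphi)\alpha^2=\alpha^2.$$
Fix $0<\xi<\frac14$ and put
$$\tau=\frac{\xi^2}2,\qquad C=\frac{\alpha^2}{(1-\xi)^2},\qquad T=\Big\lceil\frac r{(1-3\xi)\tau}\Big\rceil,\qquad d_j=\frac1{C\tau(j+\xi T)}\quad(0\le j\le T).$$

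### 5.1. The random process

Let $|V|=n$. A *$j$-state* is a weighted graph $(V,\nu,g)$ in which all defects are at most $d_j$ and $\nu(x)\le d_j/(d_Tn)$ for all $x$. In a $j$-state we have $\nu\le2/(\xi n)$. Hence $m=\nu(V)$ satisfies $p:=1-\tau m\ge1-\xi$.

Given a $j$-state with $j\ge1$ and a symmetric function $\rho:V\times V\to[0,1]$, define
$$q=g(1-\rho),\qquad M(x)=\sum_y\nu(y)(1-q(x,y)),$$
$$\Omega(x,y)=\tau\sum_z\nu(z)(1-q(x,z))(1-q(y,z))+\frac{\tau^2M(x)M(y)}p.$$
Since $\tau M\le\tau m=1-p$, we have
$$\Omega(x,y)\le\frac{\tau M(x)}p,\qquad\sum_y\nu(y)\Omega(x,y)\le\frac{\tau(\max M)^2}p.\tag{5.1}$$

**Lemma 5.1.** *There is a choice of $\rho$ with $M\le\alpha d_j$ and $2\rho=\varphi\max\{j-2,0\}\,\Omega$.*

**Proof.** Consider the compact convex set of those $\rho$ whose $\nu$-weighted row sums are at most $(\alpha-1)d_j$. On this set $M\le\alpha d_j$.

Use (5.1), together with $j\tau d_j\le1/C$ and $Cp\ge\alpha^2$. The function $\frac\varphi2\max\{j-2,0\}\Omega$ is then at most $\varphi\alpha/(2Cp)<1$. Its row sums are at most $\frac\varphi2\alpha^2d_j/(Cp)\le(\alpha-1)d_j$. Brouwer's theorem now gives the required $\rho$. $\square$

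Fix such a $\rho$ for each $j$ and each $j$-state, and set
$$u(x)=\frac{\tau M(x)}p,\qquad f(x,y)=1-\frac{(1-\varphi)\Omega(x,y)}{p(1+u(x))(1+u(y))}.$$
By (5.1) and $\tau M\le\xi\le p^2$, we have $0\le f\le1$. One step of the process produces $(V,\nu',g')$ as follows.

- For each $v\in V$, with probability $\tau\nu(v)$ we *select* $v$ and put $\nu'=\nu(\cdot)q(v,\cdot)$ and $g'=g$.
- With the remaining probability $p$, we select nothing and put $\nu'=(1+u)\nu$ and $g'=gf$.

A selected vertex has weight zero from then on, so it is never selected again.

**Lemma 5.2.** *Each step turns a $j$-state into a $(j-1)$-state. If we run $j$ steps from the $j$-state $(V,\nu,g)$, then the set $Q$ of selected vertices satisfies*
$$\mathbb P(x\in Q)=j\tau\nu(x),\qquad\mathbb P(x,y\in Q)=j(j-1)\tau^2\nu(x)\nu(y)g(x,y)\quad(x\ne y).$$

**Proof.** Selecting a vertex increases no weight and no defect. If nothing is selected, then by (5.1) each new defect is at most
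$$d_j\Big(1+\frac{\tau\alpha d_j}p\Big)+\frac{(1-\varphi)\tau\alpha^2d_j^2}{p^2}\le d_j+C\tau d_j^2\le d_{j-1}.$$
Also $1+u\le1+C\tau d_j\le d_{j-1}/d_j$. This proves the first assertion.

Expanding the definitions gives
$$\mathbb E\,\nu'(x)=\nu(x),\qquad\mathbb E\big[\nu'(x)\nu'(y)g'(x,y)\big]=\nu(x)\nu(y)g(x,y)(1+\varphi\Omega(x,y)).$$
The formula for $\mathbb P(x\in Q)$ follows by induction on $j$.

The formula for pairs is trivial for $j=1$. For $j\ge2$, either the first step selects one of $x$ and $y$, or both are selected later. By induction, the total probability is
$$(j-1)\tau^2\nu(x)\nu(y)g(x,y)\big[\,2(1-\rho(x,y))+(j-2)(1+\varphi\Omega(x,y))\,\big].$$
By Lemma 5.1, the bracket equals $j$. $\square$

In the next lemma, the implied constants depend only on $\xi$.

**Lemma 5.3.** *Run $T$ steps from a $T$-state with $\nu=1/n$. For large $r$ and all $x\ne y$,*
$$\mathbb P(x,y\in Q\text{ and }|Q|<r)\le T(T-1)\tau^2n^{-2}e^{-\Theta(r)}.$$

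**Proof.** Fix two different steps. Consider the *forced* process, which selects $x$ at one of them and $y$ at the other, and follows the usual rule at all other steps. Any history with these two selections has original probability at most $(2\tau/(\xi n))^2$ times its forced probability. There are $T(T-1)$ choices of the two steps. It therefore suffices to show that the forced process makes fewer than $r$ selections with probability at most $e^{-\Theta(r)}$.

The forced process still passes through states. Each step changes $m$ by at most $\alpha d_0=O(1/T)$, and at unforced steps the expected change is zero. By Azuma's inequality and a union bound, $m\ge1-\xi$ throughout, except with probability at most $e^{-\Theta(T)}$.

Over the unforced steps, the number of selections minus the sum of the values $\tau m$ is a martingale with increments at most $1$. Apart from another event of probability at most $e^{-\Theta(T)}$, its final value is at least $-\xi\tau T$. The number of selections is then at least
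$$(1-\xi)\tau(T-2)-\xi\tau T\ge(1-3\xi)\tau T\ge r.\qquad\square$$

### 5.2. Proof of Theorem 1.5

Put $\zeta=r^{-2}$. Choose $\xi$ so small that $d_T\ge\frac1{(\alpha^2+\gamma)r}+\zeta$ for all large $r$.

Suppose that $G$ has no fractional $K_r$-decomposition. By Farkas' lemma there is $w:E(G)\to\mathbb R$ whose sum is nonnegative on every copy of $K_r$ and negative on $E(G)$. Let $g$ equal $1$ on the edges with $w<0$, equal $1-\zeta$ on the other edges, and vanish on non-edges. Then $(V(G),1/n,g)$ is a $T$-state.

Run the process from this state and define
$$g^*(x,y)=\frac{n^2}{T(T-1)\tau^2}\,\mathbb P(x,y\in Q\text{ and }|Q|\ge r).$$
By Lemma 5.2, $Q$ is a clique of $G$ with probability one. A clique on at least $r$ vertices has a fractional $K_r$-decomposition with equal weights. Thus $g^*$ is a nonnegative combination of copies of $K_r$ in $G$.

For large $r$, Lemmas 5.2 and 5.3 give $(1-\zeta)g\le g^*\le g$. So $g^*\ge1-\zeta$ on the edges with $w<0$, and $g^*\le1-\zeta$ on the other edges. Hence
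$$0\le\sum_{xy\in E(G)}w(xy)g^*(x,y)\le(1-\zeta)\sum_{xy\in E(G)}w(xy)<0,$$
a contradiction. $\square$

## 6. Concluding remarks

We have not determined $\delta^*_{K_4}$. Theorem 1.3 and [3] leave the range
$$0.803<\delta^*_{K_4}\le0.87.$$
For large $r$, writing $\delta^*_{K_r}=1-\frac1{c_rr}$, they and Theorem 1.5 leave
$$\frac{1+\sqrt2}2-o(1)\le c_r\le1+\frac{\sqrt3}2+o(1).$$

The constant $0.87$ is not fully optimized, but adjusting the parameters cannot close the gap. For $r=4$, conditions (C1) and (C3) imply $8d^2\le(1-5d)(1-3d)$, which forces $d\le\frac17$.

One source of loss is that the defect of $x$ in the link $L_v$ is really $K(x)-(k\circ D)(x,v)$, whereas we only use the bound $K(x)$. Exploiting this slack would require edge weights that depend on $v$. It would be interesting to know whether such a refinement reaches the lower bounds of [3].
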